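\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Brownian loops around the exit point]{Brownian loops around the exit point and Makarov's theorem in arbitrary plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We run a planar Brownian motion until it leaves an arbitrary open set, and we fix a set $E$ of Hausdorff dimension less than one. We show that almost surely, if the exit point lies in $E$, then the path closes loops around that point at times arbitrarily near the exit time. It is enough that $E$ be null for the gauge $r\exp((\log\frac1r)^a)$ for some $a>3/4$, and the number $3/4$ cannot be lowered, even for subsets of a line. For loops of winding number $m$ the critical exponent is $1-\frac1{4m}$. No connectivity, capacity density or doubling hypothesis is made.
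\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a version of Makarov's theorem \cite{Ma} that makes sense in every plane domain. In a simply connected domain, a set of dimension less than one has harmonic measure zero. In a general domain such a set may carry all of the harmonic measure. A natural explanation would be that a Brownian path can end on so small a set only after closing small loops around its endpoint, which a connected boundary does not allow. We prove that this is the case, and we find the critical size of the set.

We first fix some notation. Let $\Omega\subset\CC$ be an open set with non-polar complement, and let $W$ be a Brownian motion started at $z_0\in\Omega$. We write $\tau$ for its exit time from $\Omega$ and $\xi=W_\tau$ for its exit point. The law $\omega$ of $\xi$ is the harmonic measure.

Given $m\in\mathbb Z$, a point $x$ and a time interval $J$, we say that $W$ has an {\it $m$-loop around $x$ in $J$} if there are $s<s'$ in $J$ such that $W_s=W_{s'}$ and the closed curve $W|_{[s,s']}$ avoids $x$ and has winding number $m$ around $x$. By Borsuk's separation criterion, a compact piece of the path that avoids $x$ separates $x$ from $\infty$ exactly when it contains an $m$-loop around $x$ for some $m\ne0$. The path {\it surrounds its exit point} if it has such a loop around $\xi$ in $(s,\tau)$ for every $s<\tau$.

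For $0<a<1$ and $m\geq1$ we set
$$\vphi_a(r)=r\exp\Bigl(\bigl(\log\tfrac1r\bigr)^a\Bigr),\qquad a_m=1-\frac1{4m},$$
and we denote by $\HH^{\vphi_a}$ the Hausdorff measure with gauge $\vphi_a$. A set of dimension less than one is null for all these measures. Our main result is the following.

\begin{theorem}\label{teo1}
Let $\Omega\subset\CC$ be an open set with non-polar complement, let $m\geq1$ and $a_m<a<1$, and suppose that $\HH^{\vphi_a}(E)=0$. Then, almost surely on the event $\{\xi\in E\}$, the path has an $m$-loop around $\xi$ in $(s,\tau)$ for every $s<\tau$.

In particular, if $\dim_H E<1$, or just $\HH^{\vphi_a}(E)=0$ for some $a>3/4$, then almost every path that exits at a point of $E$ surrounds its exit point.
\end{theorem}

A path in a simply connected domain cannot surround its exit point. So Theorem \ref{teo1} contains Makarov's lower bound for the dimension of harmonic measure, which is not used in the proof.

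To our knowledge, the question whether sets of dimension less than one are always surrounded goes back to Bishop's papers \cite{Bi1} and \cite{Bi2}, and it has remained open. In \cite{Bi1}, answering a question of Burdzy, Bishop characterized the sets $E\subset\R$ for which the path in $\CC\setminus E$ meets the line on both sides of $\xi$, arbitrarily near $\xi$. This property is weaker than surrounding. Earlier, {\O}ksendal \cite{Ok} had used Brownian motion to show that sets of dimension less than $1/2$ have zero harmonic measure under a density condition on the boundary. For general sets, a first moment bound and the value of the disconnection exponent, found by Lawler, Schramm and Werner \cite{LSW}, give surrounding when $\dim_HE<1/4$. That argument does not use the fact that $\xi$ is the {\it first} boundary point on the path.

Let us describe the proof. One step, the choice of a good set, follows the work of Azzam, Mourgoglou and Tolsa \cite{AMT} on the two-phase problem for harmonic measure. They start from two measures that are related only at the top scale and need not be doubling. A maximal function gives a large set $G$ on which the measures are comparable at all scales, and this comparability is then converted into an upper density bound on $G$ \cite[Lemmas 2.12 and 4.1]{AMT}. We apply the maximal function argument to $\omega$ and to the part of $\omega$ that comes from paths without loops. The top scale hypothesis is supplied by L\'evy's zero-one law.

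The density bound in \cite{AMT} rests on the Alt--Caffarelli--Friedman formula for two disjoint domains. Here there is only one domain, and we count the critical points of the Green function $u$. Suppose that there are about $\theta/t$ critical points above $G$ at which $u\approx t$. We show that a typical component of $\{u\le t\}$ can then be circled by passing between level $t$ and level $t/\theta$ at most four times, at a cost of about $\theta$ each time. Since loops are rare on $G$, the sum of $\theta^4$ over $N$ dyadic levels is bounded up to logarithms. So the sum of $\theta$ is at most about $N^{3/4}$, and this sum controls $\log|\nabla u|$. The link between critical points, $\log|\nabla u|$ and dimension is due to Carleson \cite{Ca} and to Jones and Wolff \cite{JW}. The final passage from derivative bounds to Hausdorff measure follows the simply connected case, as in \cite{Ma} and \cite[Chapter 10]{Po2}.

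In simply connected domains Makarov's sharp gauge corresponds to the exponent $a=1/2$, up to an iterated logarithm. One might expect the same gauge in Theorem \ref{teo1}, but this is false.

\begin{proposition}\label{p:example}
For each $m\geq1$ there is a non-polar compact set $E\subset\R$ with $\HH^{\vphi_a}(E)=0$ for all $a<a_m$ and with the following property. For $\Omega=\CC\setminus E$, almost surely there is $s<\tau$ such that the path has no $m'$-loop around $\xi$ in $(s,\tau)$ with $|m'|\ge m$.
\end{proposition}

Thus $a_m$ is the critical exponent for every $m$. We do not decide the endpoint case $a=a_m$. Proposition \ref{p:example} is proved in Section \ref{sec:ex}.

Finally, Theorem \ref{teo1} has a consequence in the spirit of McMillan's twist point theorem for simply connected domains \cite{Mc} (see \cite{ON} for a stochastic proof of the latter).

\begin{corollary}
Almost surely on the event
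$$\liminf_{r\to0}\frac{\log\omega(B(\xi,r))}{\log r}<1,$$
the path has loops of every non-zero winding number around $\xi$ in every interval $(s,\tau)$. In particular, a continuous branch of $\arg(W_s-\xi)$ is unbounded as $s\uparrow\tau$.
\end{corollary}

Indeed, for $\alpha<1$ the set where $\limsup_{r\to0} r^{-\alpha}\omega(B(x,r))=\infty$ is $\HH^\alpha$-null. We apply Theorem \ref{teo1} to these sets with $\alpha$ rational, and we use a reflection for negative winding numbers.

\section{Preliminaries}

The integer $m\geq1$ is fixed throughout. In Sections \ref{sec:red}--\ref{sec:dens}, the constants $c$, $C$ and those implicit in $\lesssim$ may depend on $m$, on the exponents, and on the compact set and the pole under consideration, unless they are called absolute. They never depend on the scale.

\subsection{Green function and Green lines}\label{ss:green}

Let $K\subset\CC$ be compact, non-polar and totally disconnected, and let $z_0\in\CC\setminus K$. Let $\omega$ and $u$ be the harmonic measure and the Green function of the domain $\widehat\CC\setminus K$ with pole $z_0$, normalized so that $\Delta u=\omega-\delta_{z_0}$. In this subsection we assume that $u$ extends continuously by $0$ to $K$. The following facts are classical; see \cite{BC} and \cite{GM}.

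The {\it order} of a critical point of $u$ is its multiplicity as a zero of $\partial u$. For $t>0$ there are finitely many critical points in $\{u\geq t\}$. We call $t$ {\it regular} if it is not a critical value. Each component of $\{u<t\}$ is simply connected and meets $K$.

A component of $\{u\le t\}$ will be called a {\it component of level $t$}. For regular $t$ these are finitely many closed Jordan domains, and for large $t$ there is only one. As $t$ decreases they split only at critical values. If the boundary of a component of level $t$ carries critical points of total order $q$, then that component contains exactly $q+1$ components of $\{u<t\}$.

We call $|\nabla u|\,|dz|$ the {\it flat metric}. A component $P$ of regular level has a boundary of flat length $\omega(P)$. Flat length on $\{u=t\}$ is also the law of the first point at which $W$, started at $z_0$, meets $\{u=t\}$.

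The gradient lines of $u$ that issue from $z_0$ are indexed by $x\in\TT=\R/\mathbb Z$. The line $x$ descends to a level $b(x)\geq0$, and if $b(x)>0$ it ends at a critical point. At most $q+1$ lines end at a critical point of order $q$. Let $f(x+iy)$ be the point of the line $x$ at which $u=y$. Then $f$ is an injective conformal map on the slit half-cylinder
$$S=\{x+iy:\ x\in\TT,\ y>b(x)\},$$
and it carries the Euclidean metric to the flat metric.

For regular $t$, the set $Z(t)=\{x:b(x)\geq t\}$ is finite. We call the components of $\TT\setminus Z(t)$ the {\it arcs of level $t$}. For each such arc $I$, the curve $f(I+it)$ lies on the boundary of one component $P$ of level $t$, and we say that $I$ is an {\it arc of $P$}. These curves cover $\partial P$ except for finitely many points. So the arcs of $P$ have total length $\omega(P)$.

\subsection{Closing a loop}

Hyperbolic metrics have curvature $-1$.

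\begin{lemma}\label{l:loop}
Let $U\subset\CC$ be a bounded domain, let $\psi:B(0,4)\to U$ be univalent, and set $D_j=\psi(B(0,j))$. Suppose that $D_1$ contains the hyperbolic disc of $U$ with center $\psi(0)$ and radius $\rho\le1$. Let $\gamma$ be a non-contractible closed curve in $U$ through $\psi(0)$, of hyperbolic length at most $\ell$. Then there is a stopping time $\sigma$ such that, for every $z\in\overline{D_1}$, the following holds with $\PP_z$-probability at least $c\rho e^{-\ell}$, where $c>0$ is absolute: $W[0,\sigma]\subset U$, $W_\sigma\in\overline{D_1}$, and $W|_{[0,\sigma]}$ has a closed subpath that is freely homotopic to $\gamma$ in $U$.
\end{lemma}

\begin{proof}
Lift $\psi$ to the universal cover $\mathbb D$ of $U$. Let $\widetilde D_j$ be the resulting lifts of the $D_j$, and let $\Phi$ be the deck transformation defined by $\gamma$. The sets $\widetilde D_4$ and $\Phi(\widetilde D_4)$ are disjoint. The lift $\widetilde W$ of $W$ that starts in the closure of $\widetilde D_1$ is a time-changed Brownian motion in $\mathbb D$. Let $\sigma$ be the time at which it reaches the closure of $\Phi(\widetilde D_1)$.

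With probability at least $c$, before leaving $\widetilde D_3$ the path $\widetilde W$ traces a closed curve $\Gamma$ that separates the closure of $\widetilde D_1$ from $\partial\widetilde D_3$. When it leaves $\widetilde D_3$, it is within hyperbolic distance $\ell+C$ of the center of a hyperbolic disc of radius $\rho$ contained in $\Phi(\widetilde D_1)$. It then hits that disc with probability at least $ce^{-\ell}/\log(4/\rho)\geq c'\rho e^{-\ell}$. If it does, it crosses $\Phi(\Gamma)$ before time $\sigma$. So $\widetilde W_{s'}=\Phi(\widetilde W_s)$ for some $s<s'\le\sigma$, and $W|_{[s,s']}$ is the required subpath.
\end{proof}

\section{Initial reductions}\label{sec:red}

For a compact set $K$, let $\tau_K$ be its hitting time. Let $N_K$ be the event that $\tau_K<\infty$ and that $W$ has no $m$-loop around $W_{\tau_K}$ in $[0,\tau_K)$.

\subsection{Reduction to a pole from which loops are unlikely}

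We may assume that the set $E$ in Theorem \ref{teo1} is Borel.

\begin{lemma}\label{l:levy}
If the conclusion of Theorem \ref{teo1} fails, then for every $\ve>0$ there are a compact set $K\subset E$ and a point $z_0\notin K$ such that $\PP_{z_0}(N_K)>1-\ve$.
\end{lemma}

\begin{proof}
Let $A$ be the event that $\xi\in E$ and that there is no $m$-loop around $\xi$ in $[0,\tau)$. By the Markov property at a suitable rational time, $\PP_z(A)>0$ for some $z\in\Omega$. Let $\tau_j\uparrow\tau$ be the exit times of an exhaustion of $\Omega$ by relatively compact open sets. If a path belongs to $A$, so does its shift by $\tau_j$. Hence
$$\PP_{W_{\tau_j}}(A)\geq\PP_z(A\mid\mathcal F_{\tau_j}).$$
The event $A$ is determined by $W|_{[0,\tau)}$, so the right side tends to $1$ almost surely on $A$, by L\'evy's zero-one law. Thus $\PP_{z_0}(A)>1-\ve$ for some $z_0\in\Omega$. Choose a compact set $K\subset E\cap\partial\Omega$ with $\PP_{z_0}(A,\,\xi\in K)>1-\ve$. On this event $\tau=\tau_K$ and $N_K$ occurs.
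\end{proof}

\subsection{Reduction to sets that are almost uniformly perfect}

\begin{lemma}\label{l:prune}
There is $A=A(m)\geq1$ with the following property. Given a compact set $K$, a point $z_0\notin K$ and $\ve>0$, there are $k_0$ and a compact set $K'\subset K$ such that $\PP_{z_0}(N_{K'})\geq\PP_{z_0}(N_K)-\ve$ and
\begin{equation}\label{e:perfect}
K'\cap\{y:\ k^{-A}2^{-k}\le|y-x|\le2^{-k}\}\neq\varnothing\quad\text{for all $x\in K'$, $k\geq k_0$.}
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho_k=k^{-A}2^{-k}$, and take $k_0\ge2$ with $2^{-k_0}<\dist(z_0,K)$. Suppose that $F$ is compact, $x\in F$, $k\geq k_0$, and $F$ misses the annulus $\{\rho_k\le|y-x|\le2^{-k}\}$. Then we call $F\cap B(x,\rho_k)$ a {\it $k$-island} of $F$ with center $x$. It is compact and relatively open in $F$.

Starting from $K$, remove one island at a time, always with the least possible $k$, for as long as there are any. Let $K'$ be the intersection of the resulting compact sets. The centers of two removed $k$-islands are more than $2^{-k}$ apart, so only finitely many are removed for each $k$. If $K'$ had a $k$-island, then by compactness so would all late sets of the sequence. The process would then go on removing islands of index at most $k$ forever, which is impossible. This proves \eqref{e:perfect}.

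Let $F_k$ be the union of the removed $k$-islands. If $N_K$ occurs, then so does $N_{K'}$ or one of the $N_{F_k}$, according to the position of $W_{\tau_K}$. It is therefore enough to prove that $\PP_{z_0}(N_{F_k})\le C(m)k^{-2}$, and then to take $k_0$ large.

Fix one island of $F_k$, with center $x$. Let $h(z)$ be the $\PP_z$-probability that $W$ first meets $F_k$ in this island. Let $g(z)\le h(z)$ be the probability that this happens and $N_{F_k}$ occurs. The annulus $\{\rho_k<|y-x|<2^{-k-1}\}$ misses $F_k$, so $h$ is harmonic there. We claim that, for some $c=c(m)>0$ and all $j\geq0$ with $4^{j+1}\rho_k\le2^{-k-1}$,
$$g(z)\le(1-c)^jh(z)\quad\text{whenever }|z-x|\geq4^j\rho_k.$$

This is trivial for $j=0$. In the inductive step we may assume that $|z-x|=4^j\rho_k=:r$, by the strong Markov property. Let $\sigma$ be the exit time from $\{r/2<|y-x|<2r\}$, and let $L$ be the event that $W$ has an $m$-loop around $x$ in $[0,\sigma]$. This event has a positive probability that depends only on $m$, for instance by Lemma \ref{l:loop}. The loop winds $m$ times around every point of the island. Also $h(W_\sigma)\approx h(z)$ by Harnack's inequality. Hence
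$$g(z)\le\EE_z[g(W_\sigma);L^c]\le(1-c)^{j-1}\,\EE_z[h(W_\sigma);L^c]\le(1-c)^jh(z).$$

We can take $j\geq A\log_4k-3$. For $A$ large this gives $g(z_0)\le C(m)k^{-2}h(z_0)$, and we sum over the islands of $F_k$.
\end{proof}

Condition \eqref{e:perfect} gives a capacity density condition with a very small loss. The construction of the measure $\mu$ below is the usual one for uniformly perfect sets; compare \cite{Po1}.

\begin{lemma}\label{l:flux}
Let $K\neq\varnothing$ be a totally disconnected compact set that satisfies \eqref{e:perfect} in place of $K'$. Then $u$ extends continuously by $0$ to $K$, and for all small $t$ every component $P$ of $\{u<t\}$ satisfies
\begin{equation}\label{e:flux}
\omega(P)\gtrsim\frac t{\log\log(1/t)}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $k_0$ is large. Fix $x\in K$ and $k\geq k_0$. Set
$$n_0=k,\qquad n_{j+1}=n_j+\lceil A\log_2(n_j+1)\rceil+3,\qquad r_j=2^{-n_j}.$$
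Then $n_j\le2^jk$, so $\log(r_j/r_{j+1})\lesssim j+\log k$. By \eqref{e:perfect}, each closed disc of radius $r_j$ centered on $K$ contains two closed discs of radius $r_{j+1}$ that are centered on $K$ and lie at least $2r_{j+1}$ apart. Start from $\overline B(x,2^{-k})$ and split the mass equally at each step. This gives a probability measure $\mu$ on $K\cap\overline B(x,2^{-k})$ with $\mu(B(z,r_j))\le2^{-j}$ for all $z$ and $j$. Thus
\begin{equation}\label{e:mu}
\sup_z\int\log^+\frac{2^{-k}}{|z-y|}\,d\mu(y)\le\sum_{j\geq0}2^{-j}\log\frac{r_j}{r_{j+1}}\lesssim\log k.
\end{equation}

The Green potential of $\mu$ in $B(x,2^{2-k})$ is at most $C\log k$ everywhere and at least $c$ on $\overline B(x,2^{1-k})$. By optional stopping,
\begin{equation}\label{e:bourgain}
\PP_z\bigl(W\text{ hits $K$ before leaving }B(x,2^{2-k})\bigr)\gtrsim\frac1{\log k}\quad\text{for }z\in\overline B(x,2^{1-k}).
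\end{equation}
Iterating this, we get
\begin{equation}\label{e:decay}
\sup_{\overline B(x,2^{2-k})}u\lesssim e^{-ck/\log k},
\end{equation}
which proves the continuity of $u$.

Let $t<u(\infty)/2$, so that the components $P$ of $\{u<t\}$ lie in a fixed bounded set. Take $x\in K\cap P$, put $d=\dist(x,\partial P)$, and let $k\geq k_0$ be the least integer with $2^{-k}\le d/2$. Then $d\lesssim2^{-k}$. If $k>k_0$, then $\overline B(x,2^{2-k})$ meets $\partial P$, where $u=t$. So \eqref{e:decay} shows that $\log k\lesssim\log\log(1/t)$ for small $t$.

Since $P$ is simply connected, Koebe's theorems give
$$G_P(z,y)\lesssim1+\log^+\frac{\dist(y,\partial P)}{|z-y|}$$
for its Green function. Hence $G_P\mu\lesssim\log k$, by \eqref{e:mu}. In $P$, the function $t-u$ is the Green potential of $\omega|_P$, and it equals $t$ on $K\cap P$. Therefore
$$t=\int G_P(\omega|_P)\,d\mu=\int_PG_P\mu\,d\omega\lesssim\omega(P)\log k.$$
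\end{proof}

A compact set with $\HH^{\vphi_a}(K)=0$ has zero length, so it is totally disconnected. By Lemmas \ref{l:levy} and \ref{l:prune}, Theorem \ref{teo1} follows from the next statement.

\begin{proposition}\label{p:main}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let $K$ be a totally disconnected compact set that satisfies \eqref{e:perfect} in place of $K'$, and suppose that $\PP_{z_0}(N_K)\geq1-\delta/2$ for some $z_0\notin K$. Then $\HH^{\vphi_a}(K)>0$ for $a_m<a<1$.
\end{proposition}

The proof occupies Sections \ref{sec:good}--\ref{sec:dens}, where $\Omega=\CC\setminus K$ and $\PP=\PP_{z_0}$. The value of $\delta$ is fixed in Lemma \ref{l:event}. We put $t_k=2^{-k}t_0$, where $t_0<\min(u(\infty)/2,\,1/100)$ is chosen so that \eqref{e:flux} holds for $t\le t_0$ and all the $t_k$ are regular.

\section{The good set $G$}\label{sec:good}

Let $\beta$ be the part of the harmonic measure that comes from paths with loops:
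$$\beta(F)=\PP(\xi\in F,\ N_K^c).$$
Then $\beta(K)\le\delta/2$. Following \cite[Lemma 2.12]{AMT}, with components in place of balls, we define
$$G=\{x\in K:\ \beta(P)\le\delta\,\omega(P)\text{ for every component $P\ni x$ of regular level}\}.$$
The sets $P\cap K$ are open and closed in $K$, they are countable in number, and any two are nested or disjoint. So $G$ is compact. Passing to the maximal elements of finite families of such sets, we get $\omega(K\setminus G)\le\beta(K)/\delta$. Hence
\begin{equation}\label{e:G}
\omega(G)\geq\tfrac12.
\end{equation}

We call a component {\it live} if it meets $G$. Let $\cC$ be the set of critical points $\zeta$ such that the component of level $u(\zeta)$ containing $\zeta$ is live. A {\it dead branch born at $s$} is a component of $\{u<s\}$ that misses $G$ but lies in a live component of level $s$. Distinct dead branches are disjoint.

For regular $t$, let $n(t)$ be the number of live components of level $t$, and let $d(t)$ be the number of dead branches born at levels greater than $t$. By the splitting rule of Section \ref{ss:green},
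$$\nu(t):=1+\sum_{\zeta\in\cC,\ u(\zeta)>t}\operatorname{ord}(\zeta)=n(t)+d(t).$$
The quantity that we have to estimate is
$$\theta_k=t_k\,\nu(t_k).$$

By \eqref{e:flux}, a dead branch born at $s\in(t_N,t_0]$ has harmonic measure $\gtrsim s/\log N$. It contributes at most $2s$ to the sum $\sum_kt_kd(t_k)$. Only finitely many branches are born above $t_0$. In the same way $t_kn(t_k)\lesssim\log k$. Thus, for $k,N\geq2$,
\begin{equation}\label{e:dead}
\sum_{j\le N}t_j\,d(t_j)\lesssim\log N\qquad\text{and}\qquad\theta_k\lesssim\log k.
\end{equation}

Let $Z_G(t)$ be the set of those $x\in Z(t)$ whose Green line ends at a point of $\cC$.

\begin{lemma}\label{l:arcs}
For regular $t$ we have $\#Z_G(t)\le2\nu(t)$, and the endpoints of every arc of a live component of level $t$ belong to $Z_G(t)$.
\end{lemma}

\begin{proof}
At most $q+1\le2q$ lines end at a critical point of order $q$, which gives the first claim. Let $x$ be an endpoint of an arc $I$ of a live component $P$, and let $\zeta$ be the end of the line $x$. The closure of $f(I\times[t,b(x)])$ is a connected subset of $\{u\le u(\zeta)\}$ that meets $P$. It also contains $\zeta$. Indeed, every $\zeta'=f(x+iy)$ with $y>b(x)$ is a limit of points $f(x'+iy)$ with $x'\in I$. In the local form of $u$ at $\zeta$, a gradient line through a point close to $\zeta$ stays close to $\zeta$ until it reaches the level $u(\zeta)$. Hence the component of level $u(\zeta)$ that contains $\zeta$ also contains $P$, and $\zeta\in\cC$.
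\end{proof}

\section{Counting the critical points above $G$}\label{sec:count}

In this section we prove the main estimate.

\begin{lemma}\label{l:count}
For $N\geq3$,
$$\sum_{k\le N}\theta_k\lesssim N^{a_m}(\log N)^C.$$
\end{lemma}

\subsection{Reduction to rich levels}

Call $k\geq0$ a {\it peak} if $\theta_j\le2^{|j-k|/2}\theta_k$ for all $j\geq0$. For each $k$, the sequence $j\mapsto2^{-|j-k|/2}\theta_j$ attains its maximum at some $k^*$, by \eqref{e:dead}. Then $k^*$ is a peak, and $\theta_k\le2^{-|k^*-k|/2}\theta_{k^*}$. Using \eqref{e:dead} again for the peaks beyond $2N$, we obtain
\begin{equation}\label{e:peaks}
\sum_{k\le N}\theta_k\lesssim1+\sum_{k\le2N,\ k\text{ a peak}}\theta_k.
\end{equation}

Let $k_1$ be a large integer. We call a peak $k\geq k_1$ {\it rich} if
$$\theta_k\geq1/k\qquad\text{and}\qquad d(t_{k+1})\le\nu(t_k)/100.$$
By \eqref{e:dead}, the peaks that are not rich contribute $O(\log N)$ to \eqref{e:peaks}. So, by H\"older's inequality, Lemma \ref{l:count} will follow from
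\begin{equation}\label{e:rich}
\sum_{k\le N,\ k\text{ rich}}\theta_k^{4m}\lesssim(\log N)^C.
\end{equation}

\subsection{Components with at most two arcs}

Set $\eta=10^{-3}$. For an arc $I$, we write $3I$ for the concentric arc of three times the length.

\begin{lemma}\label{l:select}
Let $k$ be rich, and put $t'=t_{k-j}$ with $j=\lceil3\log_2\log k\rceil$. There are a regular value $t\in(t_{k+1},t_k)$ and at least $\nu(t)/3$ live components $P$ of level $t$ with the following properties.
\begin{itemize}
\item[(a)] $P$ has at most two arcs, and $\omega(P)\le10/\nu(t)$.
\item[(b)] The component $P^+\supset P$ of level $(1+\eta)t$ contains no critical point at which $u\geq(1-\eta)t$.
\item[(c)] $3I\cap Z(t')=\varnothing$ for every arc $I$ of $P$ with $|I|>t$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $k$ is a peak,
$$\nu(t_{k+1})\le3\nu(t_k)\qquad\text{and}\qquad\nu(t')\le2^{-j/2}\nu(t_k)\le(\log k)^{-3/2}\nu(t_k).$$
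Divide $(t_{k+1},t_k)$ into $200$ equal intervals. In one of them, the points of $\cC$ with those values have total order at most $\nu(t_k)/100$. Choose $t$ so that this interval contains $[(1-\eta)t,(1+\eta)t]$ and so that $t$ and $(1\pm\eta)t$ are regular. Write $\nu=\nu(t)\geq\nu(t_k)$. As $k$ is rich, $n(t)\geq0.99\nu$ and $1/\nu\le kt_k$.

By Lemma \ref{l:arcs}, the live components of level $t$ have at most $2\nu$ arcs in total. Each has at least one, so at most $(2\nu-n(t))/2$ of them have three or more. This leaves at least $(3n(t)-2\nu)/2\geq0.48\nu$ components. At most $\nu/10$ components have $\omega(P)>10/\nu$.

Suppose that (b) fails for $P$. A highest critical point in $P^+$ belongs to $\cC$, because $P^+$ does not split above it. Let $q\geq1$ be the total order of the points of $\cC\cap P^+$ with $u\geq(1-\eta)t$. Then $P^+$ contains at most $q+1\le2q$ live components of level $t$. So (b) fails for at most $\nu/50$ components.

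Suppose that $P$ satisfies (a), and that (c) fails for an arc $I$. The arc of level $t'$ that contains $I$ belongs to a live component, and $3I$ contains one of its endpoints. So $3I$ meets $Z_G(t')$. We also have $t<|I|\le10kt_k$. A given point lies in $3I$ for at most $C\log k$ disjoint arcs with lengths in this range. Hence the number of such $P$ is at most $C\nu(t')\log k$, which is less than $\nu/100$ if $k_1$ is large.

At least $0.35\nu$ components remain.
\end{proof}

\subsection{Loops around a component}

\begin{lemma}\label{l:event}
If the absolute constant $\delta$ is small enough, the following holds. For each component $P$ given by Lemma \ref{l:select} there is an event $A_P$ with
\begin{equation}\label{e:AP}
\PP(A_P)\gtrsim t_k\,\theta_k^{4m-1}(\log k)^{-C},
\end{equation}
on which $\xi\in P$ and there is a time interval $J_P=[s_P,s_P']\subset[0,\tau)$ such that
\begin{itemize}
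\item[(i)] $t_{k+2}<u(W_s)<40kt_k$ for $s\in J_P$;
\item[(ii)] $W$ has an $m$-loop around $\xi$ in $J_P$, and has none in $[s_P',\tau)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $w=\max(\omega(P),t)\le10kt_k$. Let $U$ be the component of
$$\{(1-\eta)t<u<4w\}$$
that contains $\partial P$. It misses $K$, and it is bounded if $k_1$ is large. By (b), the {\it collar} $P^+\cap\{|u-t|<\eta t\}\subset U$ is a right cylinder in the flat metric. Its circumference is $\omega(P)$, its height is $2\eta t$, and its central circle is $\partial P$.

\medskip
\noindent{\it Step 1: a short curve around $P$.} We claim that $\partial P$ is homotopic in $U$ to a curve $\gamma$ whose hyperbolic length in $U$ satisfies
\begin{equation}\label{e:length}
\ell(\gamma)\le4\log(w/t)+C\log\log k.
\end{equation}
We use the fact that holomorphic maps into $U$ do not increase hyperbolic lengths. Applied to the strip that covers the collar, it shows that a piece of $\partial P$ of flat length at most $t$ has hyperbolic length $O(1)$. So we keep $f(I+it)$ unchanged when $I$ is an arc of $P$ with $|I|\le t$.

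Now let $I$ be an arc of $P$ of length $L>t$, say $I=(0,L)$. By (b), $f$ maps the rectangle $R=I\times((1-\eta)t,4w)$ into $U$. Put $L'=\min(L,t')$, and consider the polygonal line with the successive vertices
$$it,\quad\frac t2+it,\quad\frac t2+2it,\quad\frac{L'}2+2iL',\quad\frac{L'}2+2iL,\quad\frac L2+2iL.$$
We estimate the hyperbolic lengths of the images of its five sides.

The image of the first side lies on $\partial P$ and has length $O(1)$. The hyperbolic density of $R$ is at most $2/\dist(\cdot,\partial R)$. So the second and fifth sides contribute $O(1)$, and the third contributes $O(\log(t'/t))=O(\log\log k)$.

The fourth side is present only if $L>t'$. In that case, by (c), $f$ maps the wider rectangle $R'=(-L,2L)\times(t',4w)$ into $U$. This rectangle contains the upper half-disc with center $t'/2+it'$ and radius $L$. On the axis of that half-disc, the points at heights $h_1<h_2\le L/2$ above the base are at hyperbolic distance $\log(h_2/h_1)+O(1)$. The part of the fourth side that is more than $L/2$ above the base stays at distance $\gtrsim L$ from $\partial R'$. So the fourth side contributes at most $\log(L/t)+O(1)$.

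We replace $f(I+it)$ by the image of this polygonal line and of its reflection in the line $x=L/2$. This is a homotopy with fixed endpoints through $f(R)$, and the new piece has length at most $2\log(L/t)+C\log\log k$. Since $P$ has at most two arcs and $L\le w$, we get \eqref{e:length}. We orient $\gamma$ so that it has winding number $1$ around every point of $K\cap P$.

\medskip
\noindent{\it Step 2: a base disc.} We define four concentric flat discs $D_j\subset U$, of radii $jr$ for $j=1,\dots,4$, with their center on $\gamma$.
\begin{itemize}
\item If the longest arc $I=(0,L)$ of $P$ has $L>t$, the center is $f(L/2+2iL)$ and $r=L/20$. Then $D_4\subset f(R)$.
\item Otherwise $\omega(P)\le2t$ and $\gamma=\partial P$. The center is any point of $\partial P$, and $r=\eta\,\omega(P)/20$. Then $D_4$ is embedded in the collar.
\end{itemize}
In both cases $r\geq c\,\omega(P)$. In this step and the next, all constants are absolute.

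The level curve of $u$ through the center meets $D_1$ in an arc of flat length $2r$. Therefore
\begin{equation}\label{e:D1}
\PP(W\text{ hits }\overline{D_1}\text{ before }\tau)\geq2r\geq c\,\omega(P).
\end{equation}

By (b) we have $K\cap P^+=K\cap P$. So the maximum principle gives
$$\PP_z(\xi\in P)\geq1-\frac{u(z)}{(1+\eta)t}\quad\text{for }z\in P^+,$$
and the right side is at least $\eta/2$ on $\partial P$. In the first case above we have $L\le w\le2L$. So the bottom side of $I\times(t,4w)$ has harmonic measure at least $c$ in that rectangle, seen from $L/2+2iL$. In both cases, then, $\PP_z(\xi\in P)\geq c$ at the center of the discs. By Harnack's inequality in $D_4$,
\begin{equation}\label{e:D2}
\PP_z(\xi\in P)\geq c_1\quad\text{for }z\in\overline{D_2}.
\end{equation}

\medskip
\noindent{\it Step 3: use of the good set.} For $z\in D_2$, let $h(z)$ be the $\PP_z$-probability that $\xi\in P$ and that $W$ has an $m$-loop around $\xi$ between its exit time from $D_2$ and $\tau$. By the strong Markov property, $h$ is harmonic in $D_2$. Since $P$ is live, \eqref{e:D1} and Harnack's inequality give
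$$\delta\,\omega(P)\geq\beta(P)\geq c\,\omega(P)\inf_{\overline{D_1}}h\geq c'\omega(P)\sup_{\overline{D_1}}h.$$
We fix $\delta$ so small that this forces $h\le c_1/2$ on $\overline{D_1}$. Then, by \eqref{e:D2}, a path started in $\overline{D_1}$ has probability at least $c_1/2$ of ending in $P$ with no $m$-loop around $\xi$ after it leaves $D_2$.

\medskip
\noindent{\it Step 4: the event.} Since $u$ is positive and harmonic in $U$, the quotient $|\nabla u|/u$ is at most the hyperbolic density of $U$. As $u<4w$ in $U$, the disc $D_1$ contains a concentric hyperbolic disc of radius $c\,\omega(P)/w$. By \eqref{e:flux}, $\omega(P)/w\gtrsim1/\log k$.

Let $A_P$ be the event that the following three things happen in succession. First, $W$ reaches $\overline{D_1}$, for the first time at $s_P<\tau$. Next it performs the event of Lemma \ref{l:loop} for the curve $\gamma$ run $m$ times, and so returns to $\overline{D_1}$. Finally it leaves $D_2$, at a time $s_P'$, and ends in $P$ with no $m$-loop around $\xi$ in $[s_P',\tau)$.

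Properties (i) and (ii) hold on $A_P$. By the strong Markov property, \eqref{e:D1}, Lemma \ref{l:loop}, \eqref{e:length} and Step 3,
$$\PP(A_P)\gtrsim\omega(P)\Bigl(\frac tw\Bigr)^{4m}(\log k)^{-C}\gtrsim t\,\Bigl(\frac tw\Bigr)^{4m-1}(\log k)^{-C-1}.$$
By (a) and \eqref{e:dead}, $t/w\geq\min(1,t\nu(t)/10)\gtrsim\theta_k/\log k$. This proves \eqref{e:AP}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:count}]
Consider all the components $P$ selected at rich levels $k\le N$. Suppose that $A_P$ and $A_{P'}$ both occur, where $P$ and $P'$ were selected at the levels $k$ and $k'$. By (ii), the intervals $J_P$ and $J_{P'}$ must intersect. Then (i) gives $|k-k'|\lesssim\log N$. If $k=k'$ then $P=P'$, because both contain $\xi$. So at most $C\log N$ of the events occur at once. By Lemma \ref{l:select} and \eqref{e:AP},
$$(\log N)^{-C}\sum_{k\le N,\ k\text{ rich}}\nu(t_k)\,t_k\,\theta_k^{4m-1}\lesssim\sum_P\PP(A_P)\lesssim\log N.$$
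This is \eqref{e:rich}.
\end{proof}

\section{The density estimate on $G$}\label{sec:dens}

Fix $a'$ with $a_m<a'<a$. Let $X_k\subset\TT$ be the union of the arcs of the live components of level $t_k$. These sets decrease with $k$, and $|X_k|\geq\omega(G)$. By \eqref{e:G}, the set $X=\bigcap_kX_k$ has measure at least $1/2$.

For $y\le t_0$ we write $v(x,y)=\log|f'(x+iy)|$, which is a harmonic function. We also set
$$\Delta_k(x)=\dist(x,Z_G(t_{k+2})),$$
and we say that $k$ is {\it exceptional} for $x$ if $\Delta_k(x)\le3t_k$.

\begin{lemma}\label{l:growth}
For almost every $x\in X$, as $N\to\infty$,
$$\sup_{t_{N+1}\le y\le t_N}|v(x,y)|+\#\{k\le N:\ k\text{ is exceptional for }x\}=o(N^{a'}).$$
\end{lemma}

\begin{proof}
Let $x\in X_{k+2}$ and $t_{k+1}\le y\le t_k$. By Lemma \ref{l:arcs}, the disc with center $x+iy$ and radius $\min(\Delta_k(x),t_{k+2})$ lies in $S$. The map $f$ is finite and univalent on this disc, so Koebe's distortion theorem gives
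\begin{equation}\label{e:koebe}
|\nabla^jv(x,y)|\lesssim\min(\Delta_k(x),t_k)^{-j},\qquad j=1,2,3.
\end{equation}
Put
$$g_k(x)=\int_{t_{k+1}}^{t_k}y\,v_x(x,y)\,dy,\qquad V_k(x)=t_k\,v_y(x,t_k).$$
Since $\partial_y(v-yv_y)=-yv_{yy}=yv_{xx}$, we have
\begin{equation}\label{e:incr}
v(x,t_k)-v(x,t_{k+1})=g_k'(x)+V_k(x)-V_{k+1}(x).
\end{equation}

Choose a smooth function $\chi_k$ on $\TT$ that equals $1$ on $X_{k+2}\cap\{\Delta_k\geq3t_k\}$, is supported in $X_{k+2}\cap\{\Delta_k\geq t_k\}$, and satisfies $|\chi_k^{(j)}|\lesssim t_k^{-j}$ for $j=0,1,2$. Let $\psi_k=(\chi_kg_k)'$, extended by zero. By \eqref{e:koebe},
$$|\chi_kg_k|\lesssim t_k,\qquad|\psi_k|\lesssim1,\qquad|\psi_k'|\lesssim1/t_k.$$
An integration by parts gives $|\int_\TT\psi_j\psi_k|\lesssim2^{-|j-k|}$. So $\Psi_N=\sum_{k<N}\psi_k$ satisfies $\|\Psi_N\|_2^2\lesssim N$. For $N=j^4$, the set where $|\Psi_N|>N^{3/4}$ has measure $O(j^{-2})$. Consecutive fourth powers near $N$ differ by $O(N^{3/4})$, and the $\psi_k$ are bounded. By the Borel--Cantelli lemma,
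\begin{equation}\label{e:Psi}
\Psi_N(x)=O(N^{3/4})\quad\text{for almost every }x.
\end{equation}

Let $e_k(x)=t_k/\Delta_k(x)\geq1/3$ if $k$ is exceptional for $x$, and let $e_k(x)=0$ otherwise. Fix $x\in X$. If $k$ is exceptional, then the left side of \eqref{e:incr} and $\psi_k(x)$ are both $O(e_k(x))$. If it is not, then $g_k'(x)=\psi_k(x)$, and $V_k(x)$ and $V_{k+1}(x)$ are $O(1)$. On each maximal run of non-exceptional indices the terms $V_k-V_{k+1}$ telescope. The number of runs exceeds the number of exceptional indices by at most one. Consequently
\begin{equation}\label{e:v}
\sup_{t_{N+1}\le y\le t_N}|v(x,y)-v(x,t_0)|\lesssim1+|\Psi_N(x)|+\sum_{k\le N}e_k(x).
\end{equation}

By Lemma \ref{l:arcs}, for $k\geq2$,
$$|\{\Delta_k<k^{-2}t_k\}|\lesssim k^{-2}\theta_{k+2},\qquad\int_{\{\Delta_k\geq k^{-2}t_k\}}e_k\,dx\lesssim\theta_{k+2}\log k.$$
The first quantities are summable, by \eqref{e:dead}. So almost every $x$ satisfies $\Delta_k(x)\geq k^{-2}t_k$ for all large $k$. Since $a'>a_m$, Lemma \ref{l:count} gives
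$$\sum_{k\geq2}k^{-a'}\theta_{k+2}\log k<\infty.$$
It follows that $\sum_{k\geq1}k^{-a'}e_k(x)<\infty$ almost everywhere. By Kronecker's lemma, $\sum_{k\le N}e_k(x)=o(N^{a'})$. Together with \eqref{e:Psi}, \eqref{e:v} and $a'>3/4$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
By Lemma \ref{l:growth}, there are a set $X'\subset X$ of positive measure and an integer $k_2$ such that, for all $x\in X'$ and $k\geq k_2$,
\begin{itemize}
\item $|v(x,y)|\le k^{a'}$ for $t_{k+1}\le y\le t_k$, and
\item some $j\in[k,k+k^{a'}]$ is not exceptional for $x$.
\end{itemize}
For these $x$ and $k$,
\begin{equation}\label{e:tail}
\int_0^{t_k}|f'(x+iy)|\,dy\le\sum_{j\geq k}t_j\,e^{j^{a'}}\lesssim t_k\,e^{k^{a'}}.
\end{equation}
So the Green line $x$ converges to a point $f(x)$, which lies in $K$ because $u$ vanishes there.

Let $B$ be a disc of radius $r\in(t_{k+1},t_k]$ with $k\geq k_2$, and let
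$$Y=\{x\in X':f(x)\in B\}.$$
Take a maximal $t_k$-separated subset $x_1,\dots,x_M$ of $Y$. For each $l$, take $j_l\in[k,k+k^{a'}]$ that is not exceptional for $x_l$. The discs $B(x_l+it_{j_l},t_{j_l}/4)$ are disjoint and lie in $S$, so their images under $f$ are disjoint. By Koebe's one-quarter theorem, each image contains a disc with center $f(x_l+it_{j_l})$ and radius $t_ke^{-Ck^{a'}}$. By \eqref{e:tail}, all these centers lie within $Ct_ke^{k^{a'}}$ of the center of $B$. Comparing areas, we get $M\lesssim e^{Ck^{a'}}$. Hence
$$|Y|\le2Mt_k\lesssim t_k\,e^{Ck^{a'}}\lesssim\vphi_a(r).$$
Summing over any cover of $K$ by small discs, we conclude that $\HH^{\vphi_a}(K)\gtrsim|X'|>0$.
\end{proof}

This completes the proof of Theorem \ref{teo1}.

\section{The Example}\label{sec:ex}

We now prove Proposition \ref{p:example}. At each stage, the set will look locally like a line with periodic gaps, so we treat that model first. In the next lemma the constants depend only on $m$.

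\begin{lemma}\label{l:periodic}
Let $0<q\le1/2$ and $\Pi=\R\setminus\bigcup_{j\in\mathbb Z}(j-q/2,\,j+q/2)$. Start $W$ at a point $z_1$ with $|\operatorname{Im}z_1|\geq1$. The probability that, before hitting $\Pi$, the path has an $m'$-loop with $|m'|\geq m$ around some point of $\Pi$ is $O(q^{4m})$.
\end{lemma}

\begin{proof}
Put $Y(z)=q+|\operatorname{Im}z|$ and
$$\kappa(z,z')=\frac{Y(z)\,Y(z')}{(|z-z'|+Y(z)+Y(z'))^2}.$$
We first show that
\begin{equation}\label{e:escape}
\PP_z\bigl(W\text{ leaves }B(z,R)\text{ before hitting }\Pi\bigr)\lesssim Y(z)/R.
\end{equation}
The path up to its first visit to $\R$ has diameter greater than $\rho$ with probability $O(|\operatorname{Im}z|/\rho)$. Divide the rest of the path into rounds. In each round it starts on $\R$, moves a distance $q$, and then runs until it is on $\R$ again. Given the past, a round hits $\Pi$ with probability at least $c$, and it has diameter greater than $\rho$ with probability $O(q/\rho)$. For the path to leave $B(z,R)$, either the initial piece has diameter at least $R/2$, or for some $j$ the $j$-th round has diameter at least $R/(4j^2)$. Since $\sum_jj^2(1-c)^{j-1}<\infty$, we get \eqref{e:escape}.

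Let $g$ be the Green function of $\CC\setminus\Pi$, and suppose that $R=|z-z'|\gtrsim Y(z)+Y(z')$. The set $\Pi\cap B(z,CR)$ has length $\gtrsim R$, and hence logarithmic capacity $\gtrsim R$. So $g\lesssim1$ on $\overline B(z,R/3)\times\overline B(z',R/3)$. Applying \eqref{e:escape} in each variable gives $g(z,z')\lesssim\kappa(z,z')$.

By Dynkin's formula for a smooth cutoff function, a path from $z\notin B(z',2\rho)$ hits $\overline B(z',\rho)$ before $\Pi$ with probability at most $C\sup_{B(z',2\rho)}g(z,\cdot)$. Therefore, for all $z$ and $z'$,
\begin{equation}\label{e:hit}
\PP_z\bigl(W\text{ hits }\overline B(z',Y(z')/10)\text{ before }\Pi\bigr)\lesssim\kappa(z,z').
\end{equation}
(When $|z-z'|\le Y(z')/2$ this is trivial, since $\kappa\approx1$.) Cover the plane by discs of this form with bounded overlap. On each of them, $\kappa$ varies by a bounded factor in either variable. Each gap is covered by $O(1)$ of these discs.

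Along a loop as in the statement, the argument around the given point of $\Pi$ passes through $2m$ consecutive multiples of $\pi$. So the loop visits, in order, gaps $j_1,\dots,j_{2m}$ that lie alternately on the two sides of that point. In particular, consecutive indices differ and $j_1\neq j_{2m}$. The path visits a disc of the cover containing the base point of the loop, then these gaps, and then the same disc again. By \eqref{e:hit} and the strong Markov property, the probability in question is at most a constant times
$$\int_\CC\kappa(z_1,z)\,\Sigma(z)\,\frac{dx\,dy}{Y(z)^2},\qquad\Sigma(z)=\sum\kappa(z,j_1)\,\kappa(j_1,j_2)\cdots\kappa(j_{2m},z),$$
where $z=x+iy$ and the sum runs over all such sequences.

Write $Y=Y(z)$ and $d_j=|x-j|+Y$. We have $\kappa(z,j)\lesssim qY/d_j^2$, and $\kappa(j,l)\le q^2|j-l|^{-2}$ for $j\neq l$. The convolution of the sequence $(1+|j|)^{-2}$ with itself is bounded by a multiple of that sequence. Also $\max(d_j,d_l)\gtrsim1+Y$ for $j\neq l$. Thus
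$$\Sigma(z)\lesssim q^{4m}Y^2\sum_{j\neq l}\frac1{d_j^2\,d_l^2\,|j-l|^2}\lesssim\frac{q^{4m}Y^2}{(1+Y)^2}\sum_j\frac1{d_j^2}.$$
For fixed $y$, the last sum is $1$-periodic in $x$, with mean $2/Y$. Since $Y(z_1)\geq1$, the function $x\mapsto\kappa(z_1,z)$ varies by a bounded factor on unit intervals, and its integral is $O(Y)$. So the integral over $\CC$ is at most
$$Cq^{4m}\int_\R\frac{dy}{(1+|y|)^2}\lesssim q^{4m}.$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:example}]
For $k\geq1$ set
$$q_k=\frac{k^{-1/(4m)}}{2\log(k+2)},\qquad M_k=\bigl\lceil10\,e^{(\log k)^2}\bigr\rceil.$$
Let $E_0=[0,1]$ and $\ell_0=1$. To form $E_k$, replace each interval of $E_{k-1}$ by $M_k$ closed intervals of length $\ell_k$, separated by $M_k-1$ gaps of length $q_k\ell_k$. Thus $\ell_{k-1}=(M_k+(M_k-1)q_k)\ell_k$. Let $E=\bigcap_kE_k$. We have
$$|E_k|\le\exp\Bigl(-c\sum_{j\le k}q_j\Bigr)=\exp\bigl(-k^{a_m-o(1)}\bigr),\qquad\log\frac1{\ell_k}=k^{1+o(1)}.$$
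So $|E_k|\,\vphi_a(\ell_k)/\ell_k\to0$ for $a<a_m$, and $\HH^{\vphi_a}(E)=0$.

The endpoints of all the intervals belong to $E$, so every point of $E_k$ is within $\ell_{k+1}$ of $E$. It follows that $E$ is uniformly perfect: it meets $\{r/20\le|y-x|\le r\}$ for all $x\in E$ and $r\le1$. Hence \eqref{e:bourgain} holds for $E$ with a constant on the right side, by the same proof. In particular $E$ is non-polar. Iterating this estimate over annuli, we get, for $r<R$ and $R$ small,
\begin{align}
\PP_z\bigl(W\text{ leaves }B(z,R)\text{ before }\tau\bigr)&\lesssim(r/R)^c&&\text{if }\dist(z,E)\le r,\label{e:up1}\\
\omega(B(x,r))&\lesssim(r/R)^c\,\omega(B(x,4R))&&\text{if }x\in E.\label{e:up2}
\end{align}
For \eqref{e:up2}, note that $W$ reaches $\overline B(x,R)$ before $\tau$ with probability $O(\omega(B(x,4R)))$. To reach $B(x,r)$ it must then cross about $\log(R/r)$ annuli, and in each it hits $E$ with probability at least $c$.

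Put $r_k=M_{k+1}^{1/4}\ell_{k+1}$ and $R_k=M_{k+1}^{1/2}\ell_{k+1}$. Let $\tau_k$ be the hitting time of $E_k$, and let $\sigma_k$ be the first time at which $\dist(W,E)\le r_k$. For large $k$ we have $\sigma_k<\tau$, and $\sigma_k\uparrow\tau$.

For an interval $I$ of $E_k$, let $\Pi_I$ be the periodic extension of $E_{k+1}\cap I$ to $\R$. Let $F_k$ be the following event: $\operatorname{Re}W_{\sigma_k}$ lies in an interval $I$ of $E_k$, and between time $\sigma_k$ and its next visit to $\Pi_I$ the path has an $m'$-loop with $|m'|\geq m$ around a point of $\Pi_I$. If $k$ is large and $\operatorname{Re}W_{\sigma_k}\in I$, then $|\operatorname{Im}W_{\sigma_k}|\geq r_k-\ell_{k+1}$, which exceeds the period of $\Pi_I$. So Lemma \ref{l:periodic} gives $\PP(F_k)\lesssim q_{k+1}^{4m}$, and this is summable.

We claim that almost surely the following hold for all large $k$:
\begin{itemize}
\item[(1)] $W[\tau_k,\tau]$ has diameter less than $r_k$;
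\item[(2)] $W[\sigma_k,\tau]$ has diameter less than $R_k$;
\item[(3)] $\xi$ is at distance at least $2R_k$ from the endpoints of the intervals of $E_k$;
\item[(4)] $F_k$ does not occur.
\end{itemize}
Each of (1), (2) and (3) fails with probability $O(M_{k+1}^{-c})$. For (1) and (2) this follows from \eqref{e:up1}. For (3) we use \eqref{e:up2} with $R=\ell_k$ and sum over the endpoints $x$, noting that the discs $B(x,4\ell_k)$ have bounded overlap. Since $\sum_kM_k^{-c}<\infty$ for every $c>0$, the claim follows from the Borel--Cantelli lemma.

Suppose now that $W|_{[s,s']}$ is an $m'$-loop around $\xi$, with $|m'|\geq m$ and $s<s'<\tau$. If $s$ is close enough to $\tau$, then $\sigma_k\le s<\sigma_{k+1}$ for some $k$ so large that (1)--(4) hold for $k$ and $k+1$. We have
$$\dist(W_{s'},E)=\dist(W_s,E)>r_{k+1},$$
so $s'<\tau_{k+1}$ by (1). Let $I$ be the interval of $E_k$ that contains $\xi$. By (2), $W[\sigma_k,\tau]\subset B(\xi,R_k)$. By (3), this disc projects into $I$, and the sets $E_{k+1}$ and $\Pi_I$ coincide in it. Hence the loop is completed before the path returns to $\Pi_I$. So $F_k$ occurs, which contradicts (4).
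\end{proof}

\begin{thebibliography}{AMT}

\bibitem[AMT]{AMT} J. Azzam, M. Mourgoglou and X. Tolsa, {\it A two-phase free boundary problem for harmonic measure and uniform rectifiability}, Trans. Amer. Math. Soc. 373 (2020), 4359--4388; arXiv:1710.10111.

\bibitem[Bi1]{Bi1} C. J. Bishop, {\it Brownian motion in Denjoy domains}, Ann. Probab. 20 (1992), 631--651.

\bibitem[Bi2]{Bi2} C. J. Bishop, {\it Some questions concerning harmonic measure}, in Partial differential equations with minimal smoothness and applications, IMA Vol. Math. Appl. 42, Springer, 1992, 89--97.

\bibitem[BC]{BC} M. Brelot and G. Choquet, {\it Espaces et lignes de Green}, Ann. Inst. Fourier 3 (1951), 199--263.

\bibitem[Ca]{Ca} L. Carleson, {\it On the support of harmonic measure for sets of Cantor type}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 113--123.

\bibitem[GM]{GM} J. B. Garnett and D. E. Marshall, {\it Harmonic measure}, Cambridge University Press, 2005.

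\bibitem[JW]{JW} P. W. Jones and T. H. Wolff, {\it Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988), 131--144.

\bibitem[LSW]{LSW} G. F. Lawler, O. Schramm and W. Werner, {\it Analyticity of intersection exponents for planar Brownian motion}, Acta Math. 189 (2002), 179--201.

\bibitem[Ma]{Ma} N. G. Makarov, {\it On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. (3) 51 (1985), 369--384.

\bibitem[Mc]{Mc} J. E. McMillan, {\it Boundary behavior of a conformal mapping}, Acta Math. 123 (1969), 43--67.

\bibitem[\O k]{Ok} B. {\O}ksendal, {\it Brownian motion and sets of harmonic measure zero}, Pacific J. Math. 95 (1981), 179--192.

\bibitem[ON]{ON} M. D. O'Neill, {\it A geometric and stochastic proof of the twist point theorem}, Publ. Mat. 56 (2012), 41--63.

\bibitem[Po1]{Po1} Ch. Pommerenke, {\it Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. 32 (1979), 192--199.

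\bibitem[Po2]{Po2} Ch. Pommerenke, {\it Boundary behaviour of conformal maps}, Springer, 1992.

\end{thebibliography}

\end{document}
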